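\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title[Radial defocusing waves with arbitrary growth]{Global regularity for radial defocusing waves \\ with arbitrary growth in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $u_{tt}-\Delta u+f(u)=0$ in two space dimensions, where $f$ is any smooth function with $f(0)=0$ whose derivative is bounded from below. No growth condition is imposed. We prove that radial data of any size in $H^s\times H^{s-1}$, $s>1$, generate a unique global solution, which is smooth if the data are smooth. This covers nonlinearities such as $ue^{u^4}$, which lie beyond the Moser--Trudinger threshold. The proof uses a one-dimensional reformulation along characteristics and shows that a monotone force cannot concentrate energy on thin incoming shells.
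\end{abstract}

\maketitle

\noindent{\bf 2020 Mathematics Subject Classification:} 35L71, 35B65, 35B45, 35L15.

\section*{Introduction}

A classical question in the theory of nonlinear waves is whether the defocusing equation
\[
u_{tt}-\Delta u+f(u)=0
\]
has global smooth solutions for large data when $f$ grows too fast to be controlled by the energy. Global weak solutions exist under a sign condition on $f$ \cite{Strauss}. In dimension three, regularity was proved for subquintic growth in \cite{Jor}, for quintic growth in \cite{Str88,Gri}, and for a logarithmically supercritical equation with radial data in \cite{Tao07}. On the other hand, singularities do form for some supercritical defocusing systems \cite{Tao16}, and for complex-valued solutions in higher dimensions \cite{SWZ}.

In dimension two all powers are subcritical, and the threshold is the growth $e^{cu^2}$ of the Moser--Trudinger inequality. Nonlinearities of this type were treated for small data in \cite{NO}, and up to an explicit energy level in \cite{IMM06}. Struwe removed the restriction on the energy for $f(u)=ue^{u^2}$, first for radial data \cite{Str11} and then for all smooth data \cite{Str13}; see \cite{SS} for scattering, and \cite{IMM11} for ill-posedness results in the supercritical regime. To the best of our knowledge, global regularity for large data has not been proved for odd nonlinearities with faster growth, such as $ue^{u^4}$, even in the radial case.

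Here we solve the radial problem in dimension two with no condition on the growth. We only require that $f$ is smooth, that $f(0)=0$, and that $f'$ is bounded from below. We prove global existence and uniqueness for all radial data in $H^s\times H^{s-1}$ with $s>1$, and global regularity for all smooth radial data (Theorem \ref{thm:main}). If the potential grows at least quadratically, we also show that $\|u(t)\|_{L^\infty}\le C\sqrt{\log(2+t)}$.

Our starting point is the method of Lazzaroni, Molinarolo, and Solombrino \cite{LMS} for a debonding model, which builds on \cite{DMLN,RN}. They multiply a radial wave by the square root of the radius and obtain a one-dimensional equation with the kernel $1/(4r^2)$. The solution and the energy balance are then expressed by integrals along characteristics and over the dependence cone. Their analysis stops when the debonding front reaches the origin, where the kernel is singular. For our equation the origin is the only place where a singularity can form, so we need estimates along characteristics that are uniform down to $r=0$.

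To this end, we first truncate the nonlinearity and look for bounds that do not depend on the truncation (Section \ref{sec:trunc}). After dividing the solution by a large constant, we may assume that the energy is small and that the monotone part of the force vanishes on $[-1,1]$. The force then has constant sign on long pieces of each incoming characteristic.

The main new estimate concerns a force that is monotone and has constant sign (Lemma \ref{lem:key}). We split it by means of a running minimum of the solution. One part cannot concentrate on a thin shell. The other part is bounded in $L^2$ by twice the incoming wave, whatever the size of the force. It follows that the energy of thin incoming shells decays like a power of their thickness (Proposition \ref{prop:shell}). In Section \ref{sec:global} we combine this decay with a representation formula, and we obtain an approximate maximum principle along incoming characteristics.

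Some related ideas appear in earlier work. Weighted estimates along characteristics were used for radial wave maps in \cite{CT}. Bounds for one-dimensional defocusing waves that are uniform in the exponent were obtained in \cite{Tao09}. The use of the positivity of the fundamental solution in nonlinear problems goes back at least to \cite{Kel}. Our splitting is a form of the rising sun construction of Riesz \cite{Rie}, and it is followed by an iteration of Campanato type.

Both the radial symmetry and the lower bound on $f'$ are used in an essential way. We do not settle the problem for non-radial data, or under the sole sign condition $uf(u)\ge0$; see Remark \ref{rem:scope}.

\section{The problem with truncated nonlinearity}\label{sec:trunc}

We consider real-valued solutions of
\begin{equation}\label{eq:main}
\begin{dcases}
u_{tt}-\Delta u+f(u)=0 & t>0,\ x\in\R^2,\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x) & x\in\R^2,
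\end{dcases}
\end{equation}
where, for some $\lambda\ge0$,
\begin{equation}\label{hp:f}
f\in C^\infty(\R),\qquad f(0)=0,\qquad f'\ge-\lambda .
\end{equation}
We set $F(z):=\int_0^z f$ and, for an interval $I$,
\[
X^s(I):=C^0(I;H^s(\R^2))\cap C^1(I;H^{s-1}(\R^2)).
\]
Radial functions are regarded as functions of $r=|x|$. We shall use the following standard facts, see e.g.\ \cite{Sog}.

\begin{prop}\label{prop:std}
Assume \eqref{hp:f}, and suppose that $f'$ has compact support. Let $s\ge1$ and $(u_0,u_1)\in H^s\times H^{s-1}$.
\begin{enumerate}
\item[(i)] Problem \eqref{eq:main} has a solution in $X^s([0,+\infty))$. For every $T>0$ it is the only solution in $X^1([0,T])$, and in this space it depends continuously on the data in $H^1\times L^2$.
\item[(ii)] If $s\le2$, its norm in $X^s([0,1])$ is bounded in terms of $f$, $s$, and the norm of the data.
\item[(iii)] If the data belong to $C_c^\infty(\R^2)$, the solution is smooth and has compact support on bounded time intervals. It is radial if the data are radial.
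\end{enumerate}
\end{prop}

Indeed, $f$ is globally Lipschitz, so Picard's iteration applies in $X^1$. Higher regularity follows from the linear theory, since $u\mapsto f(u)$ is bounded and continuous on $H^k(\R^2)$ for every integer $k\ge1$.

Until Theorem \ref{thm:main}, we fix $\gamma\in(0,\frac14]$ and $R\ge1$, and we assume that
\begin{equation}\label{hp:data}
u_0,u_1\in C_c^\infty(\R^2)\text{ are radial},\qquad \|u_0\|_{H^{1+2\gamma}}+\|u_1\|_{H^{2\gamma}}\le R .
\end{equation}
By the Sobolev embedding, $|u_0|\le N_0-1$ for an integer $N_0$ depending only on $\gamma$ and $R$. For every integer $N\ge N_0$ we choose $\theta_N\in C^\infty(\R)$ such that $\theta_N(z)=z$ on $[-N,N]$, $0\le\theta_N'\le1$, and $\theta_N'$ has compact support. The function $f_N:=f\circ\theta_N$ satisfies \eqref{hp:f} with the same $\lambda$. We denote by $u^N$ the solution of \eqref{eq:main} with $f$ replaced by $f_N$.

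By Proposition \ref{prop:std}(ii) and interpolation, $u^{N_0}$ is bounded in $C^{0,\gamma}([0,1];H^{1+\gamma})$, hence in $C^{0,\gamma}([0,1]\times\R^2)$. As long as $|u^{N_0}|\le N_0$, all the functions $u^N$ coincide. Therefore there are $t_0\in(0,1]$ and $K_0$, depending only on $f$, $\gamma$, and $R$, such that for every $N\ge N_0$
\begin{equation}\label{eq:layer}
|u^N|\le N_0\quad\text{and}\quad [u^N]_{C^{0,\gamma}}\le K_0\qquad\text{in }[0,t_0]\times\R^2 .
\end{equation}

The function $\phi_N(z):=f_N(z)+\lambda z$ is nondecreasing and vanishes at $0$. Thus $\Phi_N(z):=\int_0^z\phi_N$ is nonnegative. We define
\[
\mathcal E_N(t):=\int_0^\infty\Big(\tfrac12(u^N_t)^2+\tfrac12(u^N_r)^2+\tfrac12(u^N)^2+\Phi_N(u^N)\Big)\,r\,dr .
\]
Since $\dot{\mathcal E}_N=(\lambda+1)\int_0^\infty u^Nu^N_t\,r\,dr\le(\lambda+1)\mathcal E_N$, we have
\begin{equation}\label{eq:gronwall}
\mathcal E_N(t)\le E_0\,e^{(\lambda+1)t},
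\end{equation}
where $E_0\ge1$ depends only on $f$, $\gamma$, and $R$.

We now fix $N\ge N_0$, $T\ge1$, and $E\ge1$ such that
\begin{equation}\label{hp:E}
\mathcal E_N(t)\le E\quad\text{for every }t\in[0,T],
\end{equation}
and we write $u$ for $u^N$. A constant is called \emph{uniform} if it depends only on $f$, $\gamma$, $R$, and $E$. In particular, uniform constants do not depend on $N$ and $T$.

\subsection{Estimates away from the origin}
As in \cite{LMS}, we introduce $h:=r^{1/2}u$, which solves
\begin{equation}\label{eq:h}
h_{tt}-h_{rr}-\frac{h}{4r^2}=-r^{1/2}f_N(u),\qquad r>0 .
\end{equation}
We also set $w(r):=r^{1/2}|u_1(r)+u_0'(r)|$.

\begin{lemma}\label{lem:far}
For $t\in[0,T]$ and $r>0$ we have
\begin{equation}\label{eq:radial}
|u(t,r)|\le\sqrt{2E/r}.
\end{equation}
Moreover, for every $r_0>0$ there is a constant $K$, depending only on $r_0$, $f$, and $E$, such that
\begin{equation}\label{eq:far}
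|u_t+u_r|(t,r)\le K\big(T+w(t+r)\big)\quad\text{for }t\in[0,T],\ r\ge r_0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $h^2\le r\int_r^\infty2|uu_r|\,d\rho\le\int_r^\infty(u^2+u_r^2)\rho\,d\rho\le2E$, which is \eqref{eq:radial}. Let $K_1$ be the maximum of $|f'|$ on $\{|z|\le\sqrt{2E/r_0}\}$. For $r\ge r_0$ it follows that $|f_N(u)|\le K_1|u|$, so \eqref{eq:h} gives
\[
|(\partial_t-\partial_r)(h_t+h_r)|\le\sqrt{2E}\,\Big(\frac1{4r_0^2}+K_1\Big).
\]
We integrate along the characteristic from $(0,t+r)$ to $(t,r)$. Since $h_t+h_r=r^{1/2}(u_t+u_r)+h/(2r)$, we obtain \eqref{eq:far}.
\end{proof}

The embedding $H^{2\gamma}(\R^2)\subset L^{2/(1-2\gamma)}(\R^2)$ and H\"older's inequality on an annulus show that
\begin{equation}\label{eq:w}
\|w\|_{L^2(I)}\le C\,(T|I|)^\gamma\quad\text{for every interval }I\subset(0,T],
\end{equation}
with $C$ depending only on $\gamma$ and $R$.

\subsection{Equivalent reformulation}
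We set
\begin{equation}\label{eq:eps}
\eps:=10^{-5}\gamma,\qquad M:=\sqrt E/\eps,\qquad v:=u/M .
\end{equation}
Let $\Pi$ be the projection of $\R$ onto $[-1,1]$, and define
\[
\psi(z):=\frac{\phi_N(Mz)-\phi_N(M\Pi(z))}{M},\qquad W(z):=\int_0^z\psi,\qquad g:=\lambda v-\frac{\phi_N(M\Pi(v))}{M}.
\]
Then
\begin{gather}
v_{tt}-v_{rr}-\frac{v_r}{r}+\psi(v)=g,\label{eq:v}\\
\psi\text{ is continuous and nondecreasing},\qquad\psi=0\text{ on }[-1,1].\label{hp:psi}
\end{gather}
Since $0\le W(z)\le M^{-2}\Phi_N(Mz)$, assumption \eqref{hp:E} yields
\begin{equation}\label{hp:small}
\int_0^\infty\Big(\tfrac12v_t^2+\tfrac12v_r^2+W(v)\Big)\,r\,dr\le\eps^2\quad\text{for }t\in[0,T].
\end{equation}
By \eqref{eq:radial} we have $|v|\le r^{-1/2}$. Hence, with $\Lambda:=2\lambda+\max_{|z|\le M}|f(z)|$,
\begin{equation}\label{hp:g}
|g|\le\Lambda r^{-1/2}\quad\text{for }t\in[0,T],\ 0<r\le1 .
\end{equation}
We fix a uniform length $\ell$ such that
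\begin{equation}\label{hp:ell}
0<\ell\le t_0/2,\qquad\Lambda\ell^{3/2}\le\eps .
\end{equation}

Given $\tau\in[\ell,T]$, we introduce the characteristic coordinates with vertex $(\tau,0)$,
\[
\xi:=\tau-t-r,\qquad\eta:=\tau-t+r,\qquad\text{so that}\quad r=\frac{\eta-\xi}2 .
\]
We regard $v$ as a function of $(\xi,\eta)$ on the triangle $\mathbf T:=\{0\le\xi\le\eta\le\ell\}$. The side $\xi=0$ is the incoming characteristic that ends at the vertex, and the side $\xi=\eta$ is the axis. Notice that time increases as $\eta$ decreases. The values on the side $\xi=0$ are denoted by
\[
V_\tau(\eta):=v|_{t=\tau-\eta/2,\ r=\eta/2}.
\]
We have $v_\xi=-\frac12(v_t+v_r)$ and $v_\eta=-\frac12(v_t-v_r)$, and \eqref{eq:v} becomes
\begin{equation}\label{eq:null}
4r\,v_{\xi\eta}=v_\eta-v_\xi-r\big(\psi(v)-g\big).
\end{equation}

We write $\|\cdot\|_\delta$ for the norm of $L^2(0,\delta)$ in the variable $\xi$. On the segment $\{\eta=\ell,\ 0\le\xi\le\ell/2\}$ we have $r\ge\ell/4$ and $t+r=\tau-\xi$. By \eqref{eq:layer}, \eqref{eq:far}, and \eqref{eq:w} there is a uniform constant $K_2\ge1$ such that $D:=K_2T$ satisfies
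\begin{equation}\label{hp:D}
\begin{gathered}
\|v_\xi(\cdot,\ell)\|_\delta\le D\delta^\gamma\quad\text{for every }\tau\in[\ell,T]\text{ and }\delta\in(0,\ell/2],\\
[v]_{C^{0,\gamma}}\le D\quad\text{in }[0,2\ell]\times\R^2 .
\end{gathered}
\end{equation}
The estimates on $v$ that follow rely only on \eqref{eq:v}--\eqref{hp:D}. These conditions are invariant under the substitution
\begin{equation}\label{eq:sym}
\big(v,\psi(z),g\big)\mapsto\big(-v,-\psi(-z),-g\big).
\end{equation}

We shall need a representation formula on the dependence cone. It is a version of Poisson's formula with data on a characteristic.

\begin{prop}\label{prop:rep}
For $\eta\in(0,\ell]$ let
\[
\Psi(\eta):=V_\tau(\eta)-\int_0^\eta\Big(\sqrt{\eta/\xi}-1\Big)v_\xi(\xi,\eta)\,d\xi .
\]
Then
\begin{equation}\label{eq:rep}
\Psi'(\eta)=\frac12\int_0^\eta\frac{r}{\sqrt{\xi\eta}}\,\big(\psi(v)-g\big)\,d\xi .
\end{equation}
\end{prop}

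\begin{proof}
Dividing \eqref{eq:null} by $2\sqrt{\xi\eta}$, we get
\[
\partial_\eta\Big(\sqrt{\eta/\xi}\;v_\xi\Big)-\partial_\xi\Big(\sqrt{\xi/\eta}\;v_\eta\Big)=-\frac{r}{2\sqrt{\xi\eta}}\big(\psi(v)-g\big).
\]
Since $\Psi(\eta)=v(\eta,\eta)-\int_0^\eta\sqrt{\eta/\xi}\,v_\xi\,d\xi$, we have
\[
\Psi'(\eta)=v_\eta(\eta,\eta)-\int_0^\eta\partial_\eta\Big(\sqrt{\eta/\xi}\;v_\xi\Big)\,d\xi .
\]
The conclusion follows because $\int_0^\eta\partial_\xi\big(\sqrt{\xi/\eta}\,v_\eta\big)\,d\xi=v_\eta(\eta,\eta)$.
\end{proof}

The difference $\Psi-V_\tau$ contains the weight $\xi^{-1/2}$, which is not square integrable. For this reason it cannot be bounded by the energy alone.

\section{Energy estimates for incoming waves}\label{sec:shell}

In this section $\tau\in[\ell,T]$ is fixed, and no constant depends on it.

\subsection{Energy flux}
The energy balance gives the following bounds along characteristics (see Appendix \ref{app:flux} for the proof).

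\begin{prop}\label{prop:flux}
For every $\xi,\eta\in[0,\ell]$ we have
\begin{equation}\label{eq:flux}
\int_0^\eta (r\,v_\xi^2)(\xi',\eta)\,d\xi'\le4\eps^2,\qquad\int_\xi^\ell (r\,v_\eta^2)(\xi,\eta')\,d\eta'\le4\eps^2 .
\end{equation}
\end{prop}

Let $A_1,A_2\in\mathbf T$ lie on the same characteristic, with radii $0<r_1\le r_2$. By \eqref{eq:flux} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:osc}
|v(A_1)-v(A_2)|\le3\eps\sqrt{\log(r_2/r_1)} .
\end{equation}

The incoming wave is described by
\[
P(\xi,\eta):=\eta^{1/2}\,v_\xi(\xi,\eta).
\]
The factor $\eta^{1/2}$ is, up to a constant, the weight $r^{1/2}$ of \eqref{eq:h} evaluated on the cone $\xi=0$. It matters below that this factor does not depend on $\xi$. From \eqref{eq:null} we obtain
\begin{equation}\label{eq:P}
-P_\eta=\frac14\eta^{1/2}\psi(v)+\zeta,\qquad
\zeta:=-\frac{\eta^{1/2}}{4r}\,v_\eta+\frac{\xi}{4r\eta}\,P-\frac14\eta^{1/2}g .
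\end{equation}
If $\xi\le\eta/2$, then $r\ge\eta/4$. Hence \eqref{eq:flux} implies
\begin{equation}\label{eq:PL2}
\|P(\cdot,\eta)\|_{\eta/2}\le4\eps .
\end{equation}

\subsection{The effect of a monotone force}
The next lemma contains the main estimate. Its constants do not depend on $\psi$.

\begin{lemma}\label{lem:key}
Let $\delta>0$, $0<\eta_1\le\eta_2$, and $\mathbf R:=[0,\delta]\times[\eta_1,\eta_2]$. Let $v\in C^1(\mathbf R)$, and let $\psi$ be continuous and nondecreasing, with $\psi(v)\ge0$ in $\mathbf R$. Define
\begin{equation}\label{eq:beta}
\beta(\xi,\eta):=\frac14\int_\eta^{\eta_2}\sigma^{1/2}\,\psi(v(\xi,\sigma))\,d\sigma .
\end{equation}
Assume that $\beta(\xi,\eta)\le\eta^{1/2}v_\xi(\xi,\eta)+a(\xi)$ in $\mathbf R$ for some $a\in L^2(0,\delta)$. Then
\begin{equation}\label{eq:key}
\|\beta(\cdot,\eta_1)\|_{\delta/2}\le2^{-1/2}\|\beta(\cdot,\eta_1)\|_\delta+2\|a\|_\delta .
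\end{equation}
\end{lemma}

\begin{proof}
We consider the running minimum
\[
m(\xi,\eta):=\min_{\xi\le\xi'\le\delta}v(\xi',\eta).
\]
It is continuous and nondecreasing in $\xi$. Moreover $0\le\psi(m)\le\psi(v)$, since $m\le v$ and every value of $m$ is a value of $v$. Let $\beta^\flat$ be defined by \eqref{eq:beta} with $m$ in place of $v$, and let $\beta^\sharp:=\beta-\beta^\flat$. Both functions lie between $0$ and $\beta$.

\smallskip
\noindent{\bf Estimate of $\beta^\flat$.} This function is nonnegative and nondecreasing in $\xi$. Therefore
\begin{equation}\label{eq:flat}
\|\beta^\flat(\cdot,\eta_1)\|^2_{\delta/2}\le\tfrac12\|\beta^\flat(\cdot,\eta_1)\|^2_\delta\le\tfrac12\|\beta(\cdot,\eta_1)\|^2_\delta .
\end{equation}

\smallskip
\noindent{\bf Estimate of $\beta^\sharp$.} We claim that for every $\eta\in[\eta_1,\eta_2]$
\begin{equation}\label{eq:sun}
\int_0^\delta\big(\psi(v)-\psi(m)\big)\,v_\xi\,d\xi\le0 .
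\end{equation}
The integrand vanishes outside $\{\xi: v>m\}$. This set is relatively open in $[0,\delta]$ and does not contain $\delta$. On each of its components, with endpoints $\xi_1<\xi_2$, the function $m$ is equal to a constant $c$. We have $v(\xi_2,\eta)=c$ and $v(\xi_1,\eta)\ge c$. The integral over the component is thus
\[
-\int_c^{v(\xi_1,\eta)}\big(\psi(z)-\psi(c)\big)\,dz\le0 .
\]
Summing over the components, we get \eqref{eq:sun}.

Now we use that $-\beta^\sharp_\eta=\frac14\eta^{1/2}(\psi(v)-\psi(m))\ge0$ and that $\beta^\sharp\le\eta^{1/2}v_\xi+a$. By \eqref{eq:sun},
\[
-\frac12\frac{d}{d\eta}\|\beta^\sharp\|_\delta^2
\le\frac\eta4\int_0^\delta\big(\psi(v)-\psi(m)\big)v_\xi\,d\xi-\int_0^\delta a\,\beta^\sharp_\eta\,d\xi
\le-\frac{d}{d\eta}\int_0^\delta a\,\beta^\sharp\,d\xi .
\]
We integrate over $(\eta_1,\eta_2)$ and recall that $\beta^\sharp(\cdot,\eta_2)=0$. This gives
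\[
\tfrac12\|\beta^\sharp(\cdot,\eta_1)\|_\delta^2\le\|a\|_\delta\,\|\beta^\sharp(\cdot,\eta_1)\|_\delta ,
\]
that is, $\|\beta^\sharp(\cdot,\eta_1)\|_\delta\le2\|a\|_\delta$. Together with \eqref{eq:flat}, this proves \eqref{eq:key}.
\end{proof}

\subsection{Decay on thin shells}
We measure the concentration of the incoming wave near the cone by
\[
S(\eta):=\sup_{0<\delta\le\eta/2}\Big(\frac\eta\delta\Big)^{\gamma}\|P(\cdot,\eta)\|_\delta ,\qquad 0<\eta\le\ell ,
\]
and we set $L:=32^{1/\gamma}$.

\begin{lemma}\label{lem:block}
If $0<\eta_1\le\eta_2\le\ell$ and $\eta_2\le L\eta_1$, then
\begin{equation}\label{eq:block}
S(\eta_1)\le16\Big(\frac{\eta_1}{\eta_2}\Big)^\gamma S(\eta_2)+144\,\eps .
\end{equation}
\end{lemma}

\begin{proof}
We work in the rectangle $\mathbf R:=[0,\eta_1/2]\times[\eta_1,\eta_2]$, where $\eta/4\le r\le\eta/2$.

\smallskip
\noindent{\bf Sign of the force.} We join $(\xi,\eta)\in\mathbf R$ to $(0,\eta)$, and then to $(0,\eta_2)$. By \eqref{eq:osc} and \eqref{eq:eps},
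\[
|v-v(0,\eta_2)|\le6\eps\sqrt{\log L}\le1\quad\text{in }\mathbf R .
\]
Thanks to \eqref{eq:sym}, we may assume that $v(0,\eta_2)\ge0$. Then $v\ge-1$ in $\mathbf R$, so $\psi(v)\ge0$ in $\mathbf R$ by \eqref{hp:psi}.

\smallskip
\noindent{\bf Estimate of the other terms.} Let $\beta$ be as in \eqref{eq:beta}. Integrating \eqref{eq:P}, we find
\begin{equation}\label{eq:Pbeta}
|P(\xi,\eta)-\beta(\xi,\eta)|\le a(\xi):=|P(\xi,\eta_2)|+\int_{\eta_1}^{\eta_2}|\zeta(\xi,\sigma)|\,d\sigma\quad\text{in }\mathbf R .
\end{equation}
Let $0<\delta\le\eta_1/2$. We estimate the three terms of $\zeta$ separately. By \eqref{eq:flux}, for every $\xi\in[0,\delta]$,
\[
\int_{\eta_1}^{\eta_2}\frac{\eta^{1/2}}{4r}|v_\eta|\,d\eta\le\int_{\eta_1}^{\eta_2}\frac2\eta\,r^{1/2}|v_\eta|\,d\eta\le4\eps\,\eta_1^{-1/2}.
\]
By Minkowski's inequality and \eqref{eq:PL2},
\[
\Big\|\int_{\eta_1}^{\eta_2}\frac{\xi}{4r\eta}|P|\,d\eta\Big\|_\delta\le\int_{\eta_1}^{\eta_2}\frac{4\eps\,\delta}{\eta^2}\,d\eta\le4\eps\,\frac\delta{\eta_1}.
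\]
By \eqref{hp:g} and \eqref{hp:ell}, for every $\xi\in[0,\delta]$,
\[
\int_{\eta_1}^{\eta_2}\frac14\eta^{1/2}|g|\,d\eta\le\Lambda\ell\le\eps\,\eta_1^{-1/2}.
\]
Hence $\|a\|_\delta\le(\delta/\eta_2)^\gamma S(\eta_2)+9\eps(\delta/\eta_1)^{1/2}$. In particular,
\begin{equation}\label{eq:A}
\Big(\frac{\eta_1}\delta\Big)^\gamma\|a\|_\delta\le A:=\Big(\frac{\eta_1}{\eta_2}\Big)^\gamma S(\eta_2)+9\eps .
\end{equation}

\smallskip
\noindent{\bf Iteration.} Let $b(\delta):=(\eta_1/\delta)^\gamma\|\beta(\cdot,\eta_1)\|_\delta$. For $\delta\in[\eta_1/4,\eta_1/2]$, inequalities \eqref{eq:PL2}, \eqref{eq:Pbeta}, and \eqref{eq:A} give $b(\delta)\le4\sqrt2\,\eps+A\le2A$. For every $\delta\le\eta_1/2$ we may apply Lemma \ref{lem:key} on $[0,\delta]\times[\eta_1,\eta_2]$. Since $\gamma\le\frac14$, it yields
\[
b(\delta/2)\le2^{-1/4}\,b(\delta)+2^{5/4}A .
\]
As $15\cdot2^{-1/4}+2^{5/4}<15$, by induction we get $b\le15A$ on $(0,\eta_1/2]$. Using \eqref{eq:Pbeta} and \eqref{eq:A} once more, we conclude that $S(\eta_1)\le16A$.
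\end{proof}

Let $j$ be the smallest integer with $2^{j}\ge16D/\eps$, and let $\eta_0:=\ell L^{-j}$. Then
\begin{equation}\label{eq:eta0}
\eta_0\le\frac\ell2,\qquad D\eta_0^\gamma\le\frac14,\qquad\log\frac{\ell}{\eta_0}\le\frac5\gamma\log\frac{32D}{\eps}.
\end{equation}

\begin{prop}\label{prop:shell}
For every $\eta\in(0,\eta_0]$ we have $S(\eta)\le5000\,\eps$.
\end{prop}

\begin{proof}
By \eqref{hp:D} we have $S(\ell)\le D$. Since $16L^{-\gamma}=\frac12$, Lemma \ref{lem:block} gives $S(\eta/L)\le\frac12S(\eta)+144\eps$. Therefore
\[
S(\ell L^{-i})\le2^{-i}D+288\,\eps\quad\text{for every integer }i\ge0 .
\]
If $\eta\le\eta_0$, then $\eta\in[\ell L^{-i-1},\ell L^{-i}]$ for some $i\ge j$. One more application of \eqref{eq:block} gives
\[
S(\eta)\le16\big(2^{-j}D+288\eps\big)+144\eps\le4753\,\eps .\qedhere
\]
\end{proof}

\section{Global evolution}\label{sec:global}

We first show that a nonnegative force cannot raise the solution much along an incoming characteristic.

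\begin{lemma}\label{lem:mono}
Let $\tau\in[\ell,T]$ and $0\le\eta_1<\eta_2\le\eta_0$. Assume that $\psi(v(\xi,\eta))\ge0$ whenever $\eta_1<\eta<\eta_2$ and $0\le\xi\le\eta$. Then
\[
V_\tau(\eta_1)\le V_\tau(\eta_2)+\tfrac14 .
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $\eta_1>0$. We estimate $\Psi-V_\tau$ at a point $\eta\le\eta_0$, splitting the integral at $\xi=\eta/2$. On the interval $(2^{-i-1}\eta,2^{-i}\eta)$, $i\ge1$, the $L^2$ norm of $\xi^{-1/2}$ is less than $1$, and that of $P$ is at most $2^{-i\gamma}S(\eta)$. Hence, by Proposition \ref{prop:shell} and \eqref{eq:eps},
\[
\int_0^{\eta/2}\sqrt{\eta/\xi}\,|v_\xi|\,d\xi=\int_0^{\eta/2}\xi^{-1/2}|P|\,d\xi\le S(\eta)\sum_{i\ge1}2^{-i\gamma}\le\frac{3}{2\gamma}\cdot5000\,\eps=\frac3{40}.
\]
For $\xi\ge\eta/2$ we have $\sqrt{\eta/\xi}-1\le2r/\eta$. Thus \eqref{eq:flux} gives
\[
\int_{\eta/2}^\eta\Big(\sqrt{\eta/\xi}-1\Big)|v_\xi|\,d\xi\le\frac2\eta\Big(\int_{\eta/2}^\eta r\,d\xi\Big)^{1/2}2\eps=\eps .
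\]
It follows that $|\Psi-V_\tau|\le\frac3{40}+\eps$ on $(0,\eta_0]$.

On the other hand, \eqref{eq:rep} and \eqref{hp:g} imply that $\Psi'(\eta)\ge-\Lambda\eta^{1/2}$ on $(\eta_1,\eta_2)$. By \eqref{hp:ell} we get $\Psi(\eta_1)\le\Psi(\eta_2)+\eps$. Therefore $V_\tau(\eta_1)\le V_\tau(\eta_2)+\frac3{20}+3\eps$, and the lemma follows.
\end{proof}

The sign of the force is not known a priori near the axis. We obtain it by a continuity argument with respect to the vertex. We write $z^\pm:=\max\{\pm z,0\}$.

\begin{prop}\label{prop:max}
For every $\tau\in[\ell,T]$ and $0\le\eta\le\eta'\le\eta_0$ we have
\[
-V_\tau(\eta')^--\tfrac12\le V_\tau(\eta)\le V_\tau(\eta')^++\tfrac12 .
\]
\end{prop}

\begin{proof}
The function
\[
\omega(\tau):=\max_{0\le\eta\le\eta'\le\eta_0}\ \max\big\{V_\tau(\eta)-V_\tau(\eta')^+,\ -V_\tau(\eta)-V_\tau(\eta')^-\big\}
\]
is continuous on $[\ell,T]$. By \eqref{hp:D} and \eqref{eq:eta0}, we have $\omega\le\frac14$ on $[\ell,2\ell]$. If the statement is false, there is $\tau>2\ell$ such that $\omega(\tau)=\frac12$ and $\omega\le\frac12$ on $[\ell,\tau]$. We use the coordinates with vertex $(\tau,0)$, and we show that $\omega(\tau)\le\frac14$.

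\smallskip
\noindent{\bf Sign of the force.} We claim that, for $\eta\in(0,\eta_0]$,
\begin{equation}\label{eq:sign}
V_\tau(\eta)\ge0\quad\Longrightarrow\quad\psi(v(\xi,\eta))\ge0\ \text{ for every }\xi\in[0,\eta].
\end{equation}
Fix $\xi\in[0,\eta]$. The points $(\xi,\eta)$ and $(\xi,\xi+\eta)$ belong to $\mathbf T$, and they lie on the incoming characteristic that ends at time $\tau-\xi\in[\ell,\tau]$. More precisely,
\[
v(\xi,\eta)=V_{\tau-\xi}(\eta-\xi),\qquad v(\xi,\xi+\eta)=V_{\tau-\xi}(\eta).
\]
We join $(0,\eta)$ to $(0,\xi+\eta)$, and then to $(\xi,\xi+\eta)$. Along this path the radius stays in $[\eta/2,\eta]$. Hence \eqref{eq:osc} gives $V_{\tau-\xi}(\eta)\ge V_\tau(\eta)-6\eps\ge-6\eps$. Since $\omega(\tau-\xi)\le\frac12$, we deduce that
\[
v(\xi,\eta)\ge-6\eps-\tfrac12\ge-1 .
\]
By \eqref{hp:psi}, this proves \eqref{eq:sign}.

\smallskip
\noindent{\bf Conclusion.} Let $0\le\eta_1<\eta'\le\eta_0$ be such that $V_\tau(\eta_1)>V_\tau(\eta')^+$. Let $\eta_2$ be the smallest number in $(\eta_1,\eta']$ with $V_\tau(\eta_2)\le V_\tau(\eta')^+$. Then $V_\tau>0$ on $(\eta_1,\eta_2)$. By \eqref{eq:sign} we may apply Lemma \ref{lem:mono}, which gives
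\[
V_\tau(\eta_1)\le V_\tau(\eta_2)+\tfrac14\le V_\tau(\eta')^++\tfrac14 .
\]
The corresponding lower bound follows by \eqref{eq:sym}. Thus $\omega(\tau)\le\frac14$, a contradiction.
\end{proof}

\begin{cor}\label{cor:bound}
Assume \eqref{hp:f}, \eqref{hp:data}, and \eqref{hp:E}. There is a constant $C$, depending only on $f$, $\gamma$, $R$, and $E$, such that
\[
|u^N|\le C\sqrt{\log(2+T)}\quad\text{in }[0,T-1]\times\R^2 .
\]
\end{cor}

\begin{proof}
Let $t\le T-1$. If $r\ge\ell/2$ we use \eqref{eq:radial}, and if $t+r\le\ell$ we use \eqref{eq:layer}. In the remaining case $\tau:=t+r$ belongs to $[\ell,T]$, and $v(t,r)=V_\tau(2r)$ with $2r\le\ell$. We apply \eqref{eq:osc} on $[\eta_0,\ell]$ and Proposition \ref{prop:max} on $[0,\eta_0]$. This gives
\[
|V_\tau(2r)|\le|V_\tau(\ell)|+3\eps\sqrt{\log(\ell/\eta_0)}+\tfrac12 .
\]
The first term on the right is at most $(\ell/2)^{-1/2}$. The second is estimated by \eqref{eq:eta0}, where $D=K_2T$. Since $u^N=Mv$ and the constants $M$, $\ell$, $K_2$ are uniform, the proof is complete.
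\end{proof}

We can now remove the truncation and prove our main result.

\begin{teo}\label{thm:main}
Let $f\in C^\infty(\R)$ be such that $f(0)=0$ and $\inf f'>-\infty$.
\begin{enumerate}
\item Let $s>1$. For all radial data $(u_0,u_1)\in H^s(\R^2)\times H^{s-1}(\R^2)$, problem \eqref{eq:main} has a unique solution
\[
u\in C^0([0,+\infty);H^s(\R^2))\cap C^1([0,+\infty);H^{s-1}(\R^2)).
\]
\item For all radial data $u_0,u_1\in C^\infty(\R^2)$, problem \eqref{eq:main} has a unique solution of class $C^\infty$ on $[0,+\infty)\times\R^2$.
\item If in addition $F(z)\ge cz^2$ for some $c>0$ and every $z\in\R$, then the solution in \textup{(1)} satisfies
\[
\|u(t)\|_{L^\infty(\R^2)}\le C\sqrt{\log(2+t)}\quad\text{for every }t\ge0 ,
\]
with $C$ independent of $t$.
\end{enumerate}
\end{teo}

\begin{proof}
(1) Let $\gamma:=\min\{\frac14,\frac{s-1}2\}$. We approximate the data in $H^s\times H^{s-1}$ by a sequence of data satisfying \eqref{hp:data} with a common $R$. Let $u^N_k$ be the corresponding solutions of the truncated problem, and let $T>1$. By \eqref{eq:gronwall}, condition \eqref{hp:E} holds with $E=E_0e^{(\lambda+1)T}$. Corollary \ref{cor:bound} provides a constant $B$, independent of $N$ and $k$, such that $|u^N_k|\le B$ in $[0,T-1]\times\R^2$.

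We fix $N\ge\max\{B,N_0\}$. By Proposition \ref{prop:std}(i), as $k\to\infty$ the functions $u^N_k$ converge in $X^1([0,T])$ to the solution $u\in X^s([0,T])$ of the truncated problem with data $(u_0,u_1)$. Then $|u|\le N$ in $[0,T-1]\times\R^2$, so $u$ solves \eqref{eq:main} there.

Any two solutions of \eqref{eq:main} in $X^s$ on a compact time interval are bounded, because $s>1$. They solve the same truncated problem and hence coincide. Since $T$ is arbitrary, (1) follows.

(2) If the data have compact support, on each bounded time interval the solution given by (1) solves a truncated problem. It is therefore smooth by Proposition \ref{prop:std}(iii). In general, we multiply the data by radial cut-off functions equal to $1$ on $\{|x|\le k\}$. By finite speed of propagation, two $C^2$ solutions whose data agree on that disk coincide on $\{|x|\le k-t\}$. Existence and uniqueness follow by letting $k\to\infty$.

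(3) Let $u_k$ be the smooth solutions of \eqref{eq:main} with the approximating data used above. The energy $\int(\frac12(u_k)_t^2+\frac12|\nabla u_k|^2+F(u_k))\,dx$ is constant in time and bounded in $k$. Given $T$ and $k$, we have $u_k=u_k^N$ in $[0,T]\times\R^2$ for $N$ large, and there $\Phi_N(u_k)=F(u_k)+\frac\lambda2u_k^2$. Since $F(z)\ge cz^2$, condition \eqref{hp:E} holds with $E$ independent of $T$ and $k$. We apply Corollary \ref{cor:bound} with $T=t+1$ and let $k\to\infty$.
\end{proof}

\begin{rem}
The theorem applies to every smooth nondecreasing function vanishing at $0$, for instance to $ue^{u^{2k}}$ with $k\ge1$ an integer and to $\sinh(\sinh u)$. It also applies to their perturbations by smooth globally Lipschitz functions vanishing at $0$. The restriction $s>1$ is natural in this generality. Indeed, a radial function that equals $|\log r|^{1/3}$ near the origin is locally in $H^1$, but for $f(u)=ue^{u^4}$ neither $f(u_0)$ nor $F(u_0)$ is locally integrable.
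\end{rem}

\begin{rem}\label{rem:scope}
The dimension enters through the scale invariance of the Dirichlet energy, which gives \eqref{eq:osc} with the same small constant at every scale. This has no analogue in dimension three. The lower bound on $f'$ provides the monotonicity needed in Lemma \ref{lem:key}. Radial symmetry ensures that no angular derivatives appear in \eqref{eq:P}. We do not know whether global regularity persists if either of the last two assumptions is dropped, even when $uf(u)\ge0$.
\end{rem}

\appendix

\section{Proof of Proposition \ref{prop:flux}}\label{app:flux}

In this appendix we use the variables $(t,r)$. Let $e:=\frac12v_t^2+\frac12v_r^2+W(v)$. Multiplying \eqref{eq:v} by $rv_t$, we obtain the local energy balance
\begin{equation}\label{eq:balance}
\partial_t(re)-\partial_r(rv_tv_r)=r\,g\,v_t .
\end{equation}
Since $W\ge0$, we have $e+v_tv_r\ge2v_\xi^2$ and $e-v_tv_r\ge2v_\eta^2$. Let $J\subset[0,T]$ be an interval of length at most $\ell$. By \eqref{hp:small}, \eqref{hp:g}, and \eqref{hp:ell},
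\begin{equation}\label{eq:work}
\int_J\int_0^\ell|g\,v_t|\,r\,dr\,dt\le\ell\cdot\Lambda\ell^{1/2}\cdot\sqrt2\,\eps\le2\eps^2 .
\end{equation}

Fix $\eta\in[0,\ell]$. We integrate \eqref{eq:balance} on the triangle $\{\tau-\eta\le t\le\tau-\eta/2,\ 0\le r\le t-\tau+\eta\}$. There is no contribution from the axis. Using \eqref{hp:small} at time $\tau-\eta/2$ and \eqref{eq:work}, we get
\[
\int_0^{\eta/2}(e+v_tv_r)(\tau-\eta+r,r)\,r\,dr\le3\eps^2 .
\]
Along this characteristic $|d\xi|=2\,dr$, so the first inequality in \eqref{eq:flux} follows.

Next, fix $\xi\in[0,\ell]$ and set $\rho:=(\ell-\xi)/2$. Notice that $\tau-\xi-\rho\ge0$. We integrate \eqref{eq:balance} on the triangle $\{\tau-\xi-\rho\le t\le\tau-\xi,\ 0\le r\le\tau-\xi-t\}$. Using \eqref{hp:small} at time $\tau-\xi-\rho$ and \eqref{eq:work}, we get
\[
\int_0^{\rho}(e-v_tv_r)(\tau-\xi-r,r)\,r\,dr\le3\eps^2 .
\]
Along this characteristic $d\eta=2\,dr$, which gives the second inequality in \eqref{eq:flux}.\qed

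\end{document}
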